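# Prime Reduced Cycles and the Generic Fibres of Word Maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a simply connected complex simple group of rank at least three, not of type $A$. We show that a word map on $G$ has irreducible generic fibre if and only if the word is not a proper power. Every word that is not a proper power is therefore almost uniformly distributed on the corresponding finite simple groups of large characteristic. In type $A$ the same is proved for the words outside the commutator subgroup. The proof reads the word as a prime reduced cycle in a graph. Matrix-valued successiveness variables then turn it into a Lyndon word without inverses.

## 1. Introduction

A question about groups sometimes rests on an elementary fact about cyclic words. This paper deals with one such question: how many solutions does the equation $w(x_1,\ldots,x_r)=g$ have in a simple group?

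Let $w\ne1$ be an element of the free group $F_r$. For a finite group $S$ let $N_w(g)$ be the number of solutions in $S^r$, and form the sum
$$\delta(w,S)=\sum_{g\in S}\Bigl|\frac{N_w(g)}{|S|^r}-\frac1{|S|}\Bigr|.\tag{1.1}$$
The word is *almost uniform* on a family of groups if $\delta(w,S)\to0$ as $|S|\to\infty$. Garion and Shalev [4] proved that the commutator is almost uniform on the finite simple groups. The problem of finding all such words has been studied since (see [12], [1], [11]). Proper powers must be set aside, since the $m$-th powers can miss a positive proportion of the group. The question is whether this is the only obstacle.

For groups of a fixed Lie type the question is geometric. We shall constantly use Borel's theorem [2]:

(1.2) *If $G$ is a connected semisimple algebraic group and $w\neq1$, the word map $w:G^r\to G$ is dominant.*

What has to be decided is whether the generic fibre of this map is irreducible.

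**Theorem 1.1.** *Let $G$ be a simply connected simple algebraic group over $\mathbf C$, of rank $n\ge3$. Let $w=v^m$, where $m\ge1$ and $v\ne1$ is not a proper power. If $G$ is of type $A$, assume that $w\notin[F_r,F_r]$. Then, for all $g$ in a dense open subset of $G$, the fibre $w^{-1}(g)$ has exactly $m^n$ irreducible components. In particular it is irreducible if and only if $w$ is not a proper power.*

**Theorem 1.2.** *Fix a Dynkin type of rank at least three and a word $w\ne1$ that is not a proper power. In type $A$ assume that $w\notin[F_r,F_r]$. There is a constant $C$ such that*
$$\delta(w,S)\le Cq^{-1/2}$$
*for every finite simple group $S$ of that type, twisted or not, over a field $\mathbf F_q$ of characteristic greater than $C$.*

The geometric question is thus settled for all words in $\mathrm{Spin}_N$ $(N\ge7)$, $\mathrm{Sp}_{2n}$ $(n\ge3)$, $F_4$, $E_6$, $E_7$ and $E_8$. We do not settle it in rank one or two, nor in type $A$ for words in the commutator subgroup. Theorem 1.2 also leaves out finitely many characteristics for each word and type.

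Our description of reduced cycles follows the study of the Ihara–Selberg zeta function by Foata and Zeilberger [3]. Recall that a word is *prime* if it is not a power of a shorter word. A *Lyndon word* is a prime word that is minimal among its cyclic rearrangements. In [3] an oriented edge $e$ of a graph and its reverse $\bar e$ are treated as unrelated letters, and a word $l=e_1\ldots e_L$ receives the weight
$$\beta_{\rm circ}(l)=b(e_1,e_2)\,b(e_2,e_3)\cdots b(e_L,e_1).\tag{1.3}$$
The *successiveness variable* $b(e,e')$ is then set to zero when $e'=\bar e$ or when $e'$ does not follow $e$. The Lyndon words that survive are the prime reduced cycles, and the zeta function can be calculated in a free monoid.

The prime reduced cycles are also the conjugacy classes of the non-powers in the fundamental group. We realize the successiveness variables inside $\mathrm{SL}_4$ and $\mathrm{Sp}_6$, as corner blocks of matrices that vanish on backtracking. At infinity, two eigenvalues of $w$ then become those of a Lyndon word in two by two matrices. No cancellation can occur in that word, and its primality is visible in a second derivative of its trace.

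Section 2 recalls a few facts on algebraic functions. Section 3 treats Lyndon words, and the successiveness matrices are built in section 4. Theorem 1.1 for $m=1$ is proved in section 5 for the symplectic groups and in section 6 for the others. Section 7 completes both theorems.

The closest earlier results known to us are those of Larsen, Shalev and Tiep [11]. They relate almost uniformity to the generic fibre. They prove it for products of two nontrivial words in disjoint variables and, in bounded rank, for words whose exponent sums are coprime. Other families are treated in [4] and [10], and products of disjoint words are studied further in [5]. For $\mathrm{SL}_2$, Bandman and Kunyavskii [1] reduce the question to the indecomposability of the trace polynomial. As far as we know, the answer for all words had not been obtained for any simple group.

Several of our tools are borrowed. Restriction to subgroups of maximal rank is used in [2] and [6], and Chebyshev polynomials appear in this context in [1]. The leading-term calculation of section 4 is akin to Tits's use of proximal elements [14]. Section 3 is a discrete analogue of the relation between closed spectral gaps and periods in Hill's equation [8].

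## 2. Algebraic functions on the base

Varieties are complex unless otherwise stated. Let $V\to Y$ be a dominant morphism of normal irreducible varieties, with $Y$ affine. Denote by $\mathcal I(V/Y)$ the integral closure of $\mathbf C[Y]$ in the field $\mathbf C(V)$. It is a normal domain, finite over $\mathbf C[Y]$. Its fraction field is the algebraic closure of $\mathbf C(Y)$ in $\mathbf C(V)$. Its elements are regular functions on $V$, because $V$ is normal.

(2.1) *The general fibre of $V\to Y$ is irreducible if and only if $\mathcal I(V/Y)=\mathbf C[Y]$.*

This is the usual criterion for geometric irreducibility in characteristic zero.

(2.2) *Let $V'\to Y'$ be another such morphism, and let $V'\to V$ be a morphism lying over a dominant morphism $Y'\to Y$. Then pull-back embeds $\mathcal I(V/Y)$ in $\mathcal I(V'/Y')$.*

Indeed, the kernel meets $\mathbf C[Y]$ in zero, and it is an ideal of a domain integral over $\mathbf C[Y]$.

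(2.3) *We have $\mathcal I(V_1\times V_2/Y_1\times Y_2)=\mathcal I(V_1/Y_1)\otimes\mathcal I(V_2/Y_2)$.*

The two maps $V_i\to\operatorname{Spec}\mathcal I(V_i/Y_i)$ have irreducible general fibres. So has their product, and (2.1) applies.

(2.4) *A connected algebraic group that acts on $V$ and preserves the map to $Y$ fixes $\mathcal I(V/Y)$ pointwise.*

This holds because each element has only finitely many conjugates over $\mathbf C(Y)$.

Finally, recall that the invertible regular functions on a connected semisimple group are constant.

## 3. Lyndon words in two by two matrices

Let $E$ be a finite ordered alphabet with an involution $e\mapsto\bar e$ without fixed points. Let $\mathcal X$ be the variety of all families $(X_e)_{e\in E}$ in $\mathrm{SL}_2$ such that
$$X_{\bar e}=X_e^{\mathsf T}.\tag{3.1}$$
It is a product of copies of $\mathrm{SL}_2$. Notice that the reverse letter receives the transpose, not the inverse. For a word $l=e_1\ldots e_L$ put $X_l=X_{e_1}\cdots X_{e_L}$ and $y=\operatorname{tr}X_l$.

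**Proposition 3.1.** *If $l$ is a Lyndon word, then $\mathbf C(y)$ is algebraically closed in $\mathbf C(\mathcal X)$.*

*Proof.* Let $\mathcal I$ be the integral closure of $\mathbf C[y]$ in $\mathbf C(\mathcal X)$, and let $m$ be its degree over $\mathbf C[y]$. Consider the points of $\mathcal X$ given by
$$X_e=\begin{pmatrix}x&n_e\\ n_{\bar e}&(1+n_en_{\bar e})/x\end{pmatrix},$$
where $x\ne0$ and the $n_e$ $(e\in E)$ are independent variables.

On the curve $n=0$ we have $y=x^L+x^{-L}$. By (2.2), restriction to that curve embeds $\mathcal I$ in $\mathbf C[x,x^{-1}]$. The connected group $\mathrm{SO}_2$ acts on $\mathcal X$ by conjugation, and one of its elements exchanges $x$ and $x^{-1}$ on the curve. By (2.4), the fraction field of $\mathcal I$ lies between $\mathbf C(x^L+x^{-L})$ and $\mathbf C(x+x^{-1})$.

The Galois group of $\mathbf C(x)$ over $\mathbf C(x^L+x^{-L})$ is dihedral. Hence $m$ divides $L$ and the intermediate field is $\mathbf C(x^{L/m}+x^{-L/m})$. There is then a regular function $Q$ on $\mathcal X$ such that
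$$y=D_m(Q),\qquad Q|_{n=0}=Q_0:=x^{L/m}+x^{-L/m},\tag{3.2}$$
where $D_m$ is the Chebyshev polynomial defined by $D_m(\xi+\xi^{-1})=\xi^m+\xi^{-m}$.

Now expand $y$ in the variables $n_e$, as a sum over the closed walks of length $L$ on the two indices $1,2$. There is no linear term. A walk that goes from $1$ to $2$ at position $i$ and returns at position $i+d$, where $1\le d<L$, contributes $n_{e_i}n_{\bar e_{i+d}}x^{L-2d}$ to the quadratic part. Positions are read modulo $L$. The walk that stays at $2$ contributes the same terms with $d=L$. The quadratic part is therefore
$$y_2=\sum_{i=1}^L\sum_{d=1}^L n_{e_i}\,n_{\bar e_{i+d}}\,x^{L-2d}.$$
When $\zeta=x^2$ satisfies $\zeta^L=1$, it factorizes:
$$y_2=x^L\Bigl(\sum_{i=1}^L\zeta^{i}n_{e_i}\Bigr)\Bigl(\sum_{j=1}^L\zeta^{-j}n_{\bar e_j}\Bigr).\tag{3.3}$$

Since $y$ has no linear term and $D_m'(Q_0)$ is not identically zero, $Q$ has no linear term either. Thus (3.2) gives $y_2=D_m'(Q_0)Q_2$, where $Q_2$ is the quadratic part of $Q$. With $\xi=x^{L/m}$ we have
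$$D_m'(Q_0)=m\,\frac{\xi^m-\xi^{-m}}{\xi-\xi^{-1}}.$$
This vanishes whenever $\zeta^L=1$ and $\zeta^{L/m}\ne1$. For each such $\zeta$ one of the two linear forms in (3.3) is then zero. In either case, using complex conjugation for the second form, we get
$$\sum_{i:\,e_i=e}\zeta^i=0\qquad\text{for every }e\in E.$$

By Fourier inversion on $\mathbf Z/L\mathbf Z$, the set of positions of each letter is invariant under translation by $L/m$. As $l$ is prime, $m=1$. ∎

For example, let $l=eef$ and let $\zeta$ be a primitive cube root of unity. The first linear form in (3.3) is $n_f-n_e$. For the square $efef$ and $\zeta=\sqrt{-1}$ it is zero.

Write $k=\mathbf C(\mathcal X)$ and $k'=k(\lambda)$, where $\lambda+\lambda^{-1}=y$. By the proposition, $k$ is linearly disjoint from every algebraic extension of $\mathbf C(y)$. For a Lyndon word $l$ this has two consequences.

(3.4) *For every nonconstant $P\in\mathbf C[Z]$, the polynomials $P(Z)\pm y$ are irreducible over $k$.*

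(3.5) *For every prime $\ell$, the element $\lambda$ is not an $\ell$-th power in $k'$.*

## 4. The successiveness matrices

From here to the end of section 6, $w\ne1$ is not a proper power. The case $r=1$ is trivial, so let $r\ge2$. We identify $G^r$ with $\operatorname{Hom}(F_r,G)$.

Choose a connected trivalent graph with fundamental group $F_r$, and let $E$ be its set of oriented edges. The conjugacy class of $w$ is a prime reduced cycle. It is thus represented by a Lyndon word $l=e_1\ldots e_L$ in which $e_{i+1}$ follows $e_i$ and $e_{i+1}\ne\bar e_i$, for all $i$ modulo $L$. The symbols $y,\lambda,k,k'$ refer to this word. The *leading term* of a Laurent series in $\tau^{-1}$ is its term of highest degree in $\tau$.

**Proposition 4.1.** *Let $G=\mathrm{SL}_4$ and $a=1$, or $G=\mathrm{Sp}_6$ and $a=2$. Let $\Delta$ be a nonzero regular function on $G^r$. There is a homomorphism $\rho:F_r\to G\bigl(k((\tau^{-1}))\bigr)$ with $\Delta(\rho)\ne0$ such that $\rho(w)$ has*

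(i) *$2a$ eigenvalues in $k((\tau^{-1}))$, with leading terms $c_j\tau^{jL}$ $(j=\pm1,\ldots,\pm a)$;*

(ii) *two eigenvalues in $k'((\tau^{-1}))$, with leading terms $c_0\lambda$ and $c_0\lambda^{-1}$.*

*All the $c_j$ are nonzero complex numbers, and $c_0=\pm1$ when $G=\mathrm{Sp}_6$.*

### 4.1. Three frames

Write matrices in blocks according to a decomposition $V_+\oplus V_0\oplus V_-$ with dimensions $a,2,a$. Put
$$\iota=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\qquad
s=\begin{pmatrix}0&0&I\\0&I&0\\-I&0&0\end{pmatrix},\qquad
u=\begin{pmatrix}I&0&0\\B&I&0\\M&C&I\end{pmatrix},$$
and $\hat\iota=\operatorname{diag}(I,\iota,I)$.

For $\mathrm{SL}_4$ take $B=(1,\sqrt{-1})^{\mathsf T}$, $C=(1,-\sqrt{-1})$ and $M=1$.

For $\mathrm{Sp}_6$ use the alternating form with matrix $s\hat\iota$. Take $B=I$, $C=-\iota$ and $M=(I-\iota)/2$. The conditions for $u$ to be symplectic are $C=-B^{\mathsf T}\iota$ and $M^{\mathsf T}-M=B^{\mathsf T}\iota B$, and they hold.

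In both cases the three *frames* $g_0=I$, $g_1=s\hat\iota$, $g_2=u$ belong to $G$. Define
$$b_{ij}=s\,g_i^{-1}g_j.$$
The *corner* of a matrix $b$ is its block $b_{++}$. When the corner is invertible, the *core* of $b$ is the Schur complement $b_{00}-b_{0+}b_{++}^{-1}b_{+0}$, where these subscripts refer to $V_+$ and $V_0$. The matrix $b_{ii}=s$ has corner zero. For $i\ne j$, block multiplication gives the next table.

| $(i,j)$ | $b_{ij}$ | corner | core |
|---|---|---|---|
| $(0,1)$ | $s^2\hat\iota$ | $-I$ | $\iota$ |
| $(1,0)$ | $\hat\iota^{-1}$ | $I$ | $-\iota$ |
| $(1,2)$ | $\hat\iota^{-1}u$ | $I$ | $-\iota$ |
| $(2,1)$ | $su^{-1}s\hat\iota$ | $-I$ | $\iota$ |
| $(0,2)$ | $su$ | $M$ | $I-BM^{-1}C$ |
| $(2,0)$ | $su^{-1}$ | $CB-M$ | $I-B(CB-M)^{-1}C$ |

For $\mathrm{SL}_4$ we have $CB-M=1$, and the last two cores are both $\sqrt{-1}\,\iota$. For $\mathrm{Sp}_6$ we have $CB-M=-(I+\iota)/2$, and they are $\iota$ and $-\iota$. Hence:

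(4.1) *For $i\ne j$, all the leading principal minors of the corner of $b_{ij}$ are nonzero, and its core is a nonzero multiple of $\iota$. For $\mathrm{Sp}_6$ the core is $\pm\iota$.*

### 4.2. The representation

At each vertex label the three outgoing edges $0,1,2$, and let $\nu(e)$ be the label of $e$. Choose signs $\varepsilon_e$ with $\varepsilon_{\bar e}=-\varepsilon_e$. Let $\Theta=\operatorname{diag}(\tau^a,\ldots,\tau)$, of order $a$, and put
$$A_e=\operatorname{diag}(\Theta,\,X_e\iota,\,\Theta^{-1}),\qquad
\rho(e)=\varepsilon_e\,g_{\nu(e)}\,A_e\,s\,g_{\nu(\bar e)}^{-1}.$$
These matrices belong to $G$. By (3.1) and the identity $X_e\iota X_e^{\mathsf T}=\iota$, we have $A_esA_{\bar e}s=-I$. Therefore $\rho(e)\rho(\bar e)=I$, and multiplication along closed paths defines a homomorphism $\rho$ on $F_r$.

When $e'$ follows $e$, define the *successiveness matrix*
$$b(e,e')=b_{\nu(\bar e)\nu(e')}.$$
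Its corner is zero if $e'=\bar e$. Otherwise (4.1) applies to it. Up to sign and conjugation, $\rho(w)$ is
$$A_{e_1}b(e_1,e_2)\,A_{e_2}b(e_2,e_3)\cdots A_{e_L}b(e_L,e_1).\tag{4.2}$$

### 4.3. The eigenvalues

Let $\sigma_j$ be the trace of $\rho(w)$ on the $j$-th exterior power. It is a Laurent polynomial in $\tau$. For $1\le j\le a$ put $d_j=a+(a-1)+\cdots+(a-j+1)$.

For such $j$, the part of highest degree of $\bigwedge^jA_e$ is $\tau^{d_j}$ times the coordinate projection onto the wedge of the first $j$ basis vectors. By (4.2), the coefficient of $\tau^{d_jL}$ in $\sigma_j$ is therefore $\pm\beta_{\rm circ}(l)$, where each variable in (1.3) is specialized to the leading principal minor of order $j$ of $b(e,e')$. Since $l$ is reduced, this is a nonzero complex number $\beta_j$. Thus
$$\sigma_j=\beta_j\tau^{d_jL}+\text{lower terms}\qquad(1\le j\le a).\tag{4.3}$$

For $h=1,2$, the part of highest degree of $\bigwedge^{a+h}A_e$ is supported on $\bigwedge^aV_+\otimes\bigwedge^hV_0$. There it acts as $\tau^{d_a}\bigwedge^h(X_e\iota)$. By Schur's formula for bordered minors, the block of $\bigwedge^{a+h}b$ on that subspace is the determinant of the corner of $b$ times $\bigwedge^h$ of its core. By (4.1), the product of $X_e\iota$ with the core that follows it is a nonzero constant multiple of $X_e$. Hence
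$$\sigma_{a+1}=\beta_ac_0\,y\,\tau^{d_aL}+\text{lower terms},\qquad
\sigma_{a+2}=\beta_ac_0^2\,\tau^{d_aL}+\text{lower terms},\tag{4.4}$$
where $c_0$ is a nonzero complex number, equal to $\pm1$ for $\mathrm{Sp}_6$.

The remaining coefficients are $\sigma_4=1$ for $\mathrm{SL}_4$, and $\sigma_5=\sigma_1$, $\sigma_6=1$ for $\mathrm{Sp}_6$. The Newton polygon of the characteristic polynomial therefore has $2a$ sides of length one, which give (i). It also has a horizontal side with residual polynomial $Z^2-c_0yZ+c_0^2$. The roots $c_0\lambda^{\pm1}$ of this polynomial are distinct, so Hensel's lemma gives (ii).

The leading terms (4.3) and (4.4) do not change in a small neighbourhood of $\rho$ in $G\bigl(k((\tau^{-1}))\bigr)^r$, for the topology of the valuation. Such a neighbourhood is Zariski dense, since $G^r$ is smooth and irreducible. We can thus move $\rho$ so that $\Delta(\rho)\ne0$. This proves Proposition 4.1. ∎

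## 5. The symplectic groups

We first fix some notation for any simply connected semisimple group $G$. Let $T$ be a maximal torus, $W$ the Weyl group and $\pi:G\to T/W$ the quotient by conjugation. An element $t\in T$ is *regular* if no root takes the value $1$ on it. In that case its centralizer is $T$, its stabilizer in $W$ is trivial, and $\pi^{-1}(\pi(t))$ is its conjugacy class [13].

Let $\mathcal I_G$ be the ring attached in section 2 to the dominant map $\pi\circ w:G^r\to T/W$. For regular $t$, the fibre of this map over $\pi(t)$ is $G\times_Tw^{-1}(t)$. As $G$ and $T$ are connected, it has as many components as $w^{-1}(t)$. By (2.1):

(5.1) *The general fibre of $w:G^r\to G$ is irreducible if and only if $\mathcal I_G=\mathbf C[T]^W$.*

For $G=\mathrm{SL}_2$, the normal affine curve $\operatorname{Spec}\mathcal I_G$ is rational by Lüroth's theorem, and it has no nonconstant unit. It is therefore a line. Thus
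$$\mathcal I_{\mathrm{SL}_2}=\mathbf C[Q],\qquad\operatorname{tr}w=P(Q),\tag{5.2}$$
for some monic polynomial $P$, of degree $d$, say. We do not know whether $d=1$, and we shall not need to.

Now let $G=\mathrm{Sp}_{2n}$ with $n\ge3$. If $\rho(w)$ has eigenvalues $t_i^{\pm1}$, put $z_i=t_i+t_i^{-1}$. Then $\mathbf C[T]^W$ is the ring of symmetric polynomials in $z_1,\ldots,z_n$.

Take $\varphi\in\mathcal I_G$. By (2.2), (2.3) and (5.2), it is determined by its restriction to the homomorphisms into $\mathrm{SL}_2^n\subset G$, and that restriction is a polynomial $\Phi(Q_1,\ldots,Q_n)$. This polynomial is symmetric by (2.4), since the factors can be permuted by conjugation in $G$.

(5.3) *Let $K\supset\mathbf C$ be a field and $\rho\in G(K)^r$. There are $q_1,\ldots,q_n$ in an algebraic closure of $K$ such that $P(q_i)=z_i$ and $\varphi(\rho)=\Phi(q_1,\ldots,q_n)$.*

To see this, form the product of the factors $Z-\Phi(q_1,\ldots,q_n)$ over the $d^n$ choices of roots $q_i$. It is a polynomial $N(Z)$ with coefficients in $\mathbf C[T]^W$. The element $N(\varphi)$ of $\mathcal I_G$ restricts to zero on $\mathrm{SL}_2^n$, so it is zero by (2.2).

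Next write, in the unique possible way,
$$\Phi=\sum_{j=0}^{d-1}\Phi_j\bigl(Q_1,\ldots,Q_{n-1},P(Q_n)\bigr)\,Q_n^j.\tag{5.4}$$
Suppose that $\Phi_j\ne0$ for some $j\ge1$. Multiply the quantities $\Phi_j(q_1,\ldots,q_{n-1},z_n)$ over all orderings of the $z_i$ and all choices of the roots $q_i$. The result is a nonzero element $\Delta$ of $\mathbf C[T]^W$.

By (1.2), $\Delta$ does not vanish identically on the homomorphisms into $\mathrm{SL}_2^{n-3}\times\mathrm{Sp}_6$. Fix a complex homomorphism into $\mathrm{SL}_2^{n-3}$ for which $\Delta$ remains a nonzero function on $\mathrm{Sp}_6^r$, and apply Proposition 4.1. We obtain a point $\rho$ with $\Delta(\rho)\neq0$ over the field
$$K=\bigcup_{h\ge1}k((\tau^{-1/h})),$$
whose residue field is $k$. All the $z_i$ lie in $K$. They can be ordered so that $z_n$ has leading term $\pm y$, while each of the others is a complex number or has leading term $c\tau^{h}$ with $c\in\mathbf C^\times$ and $h>0$.

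For $i<n$, all the roots of $P(Z)-z_i$ lie in $K$. This is clear when $z_i$ is complex. In the other case put $Z=\tau^{h/d}Z'$ and divide by $\tau^h$. The equation reduces to $Z'^d=c$, and Hensel's lemma applies.

On the other hand, $P(Z)-z_n$ is irreducible over $K$, because its reduction is irreducible by (3.4). Hence $1,q_n,\ldots,q_n^{d-1}$ are linearly independent over $K$. As $\varphi(\rho)\in K$, (5.3) and (5.4) give $\Phi_j(q_1,\ldots,q_{n-1},z_n)=0$. This contradicts $\Delta(\rho)\ne0$.

Thus $\Phi$ depends on $Q_n$ only through $P(Q_n)$. By symmetry it is a symmetric polynomial in $P(Q_1),\ldots,P(Q_n)$, so that $\varphi\in\mathbf C[T]^W$. By (5.1) the general fibre is irreducible. ∎

## 6. The other groups

For a simply connected semisimple group $G$ introduce the variety
$$\mathcal Z_G=\{(\rho,t)\in G^r\times T:\ t\text{ regular},\ \pi(\rho(w))=\pi(t)\}.$$
It is an unramified covering, with group $W$, of a dense open subset of $G^r$. In particular it is smooth, $W$ permutes its components transitively, and each component dominates $T$.

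### 6.1. Ordering the eigenvalues

(6.1) *The variety $\mathcal Z_G$ is irreducible when $G$ is of type $A_n$ $(n\ge1)$, $B_n$ $(n\ge3)$, $D_n$ $(n\ge4)$, $F_4$, $E_6$, $E_7$ or $E_8$.*

*Proof.* Let $W'$ be the stabilizer of a component. We show that $W'=W$, by induction on $\dim G$, using two remarks.

First, $W'$ fixes no nontrivial character $\chi$ of $T$. Otherwise $\chi(t)$ and its inverse would descend to rational functions on $G^r$ that are integral over $\mathbf C[G^r]$. They would be nonconstant units of that ring.

Second, consider a closed subsystem of roots to which no root of $G$ is orthogonal. Let $H\to G$ be the corresponding simply connected semisimple group, and assume that $\mathcal Z_H$ is irreducible. The points of $\mathcal Z_H$ for which $t$ is regular in $G$ form a nonempty connected set, stable under the Weyl group $W_H$. Its image lies in a single component of $\mathcal Z_G$. Hence $W'$ contains a conjugate of $W_H$. Notice also that $\mathcal Z_{H_1\times H_2}=\mathcal Z_{H_1}\times\mathcal Z_{H_2}$.

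The first remark settles $A_1$. For $A_n$ $(n\ge2)$ and $E_6$ use the subsystems $A_{n-1}$ and $D_5$. Their Weyl groups are maximal subgroups of $W$ that fix a nontrivial character, so $W'=W$.

For $D_n$ use $A_{n-1}$ and $D_{n-1}$. Then $W'$ maps onto the symmetric group and contains a change of two signs. It therefore contains all the even sign changes, and $W'=W$.

For $B_n$ use $D_n$ and $B_1\times D_{n-1}$. Then $W'$ contains the subgroup $W(D_n)$ of index two and a reflection outside it.

In the remaining cases the index of $W'$ divides each of the indices listed below, whose greatest common divisor is $1$.

| $G$ | subsystems | indices of their Weyl groups |
|---|---|---|
| $F_4$ | $B_4$, $A_2\times A_2$ | $3$, $32$ |
| $E_7$ | $A_7$, $A_1\times D_6$, $E_6$ | $72$, $63$, $56$ |
| $E_8$ | $D_8$, $A_2\times E_6$, $A_4\times A_4$ | $135$, $2240$, $48384$ |

This proves (6.1). ∎

Until the end of the section, $G$ and $w$ are as in Theorem 1.1 with $m=1$, and $G$ is not symplectic. Put
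$$\widetilde T=\operatorname{Spec}\mathcal I(\mathcal Z_G/T).$$
It suffices to prove that $\widetilde T=T$. Indeed, each element of $\mathcal I_G$ pulls back to a $W$-invariant element of $\mathcal I(\mathcal Z_G/T)$, and (5.1) then applies.

### 6.2. There is no branching

(6.2) *The covering $\widetilde T\to T$ is unramified.*

*Proof.* Suppose first that $G$ is of type $A$. Some generator then has exponent sum $N\ne0$ in $w$. For $x\in T$ let $\rho_x$ send that generator to $x$ and the others to $1$. The map $x\mapsto(\rho_x,x^N)$ sends an open subset of $T$ into $\mathcal Z_G$. By (2.2), $\widetilde T$ is an intermediate covering of the unramified covering $x\mapsto x^N$.

Suppose now that $G$ is not of type $A$, and let $\theta$ be any long root. It is conjugate to the highest root, which is a multiple of a fundamental weight. The roots orthogonal to $\theta$ therefore form a system of rank $n-1$. They give a homomorphism $\mathrm{SL}_2\times H\to G$ that induces an isogeny $T_1\times T_2\to T$ of maximal tori. The images of $T_1$ and $T_2$ have Lie algebras $\mathbf C\theta^\vee$ and $\ker\theta$.

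Restrict to the $G$-regular points of the product of $\mathcal Z_{\mathrm{SL}_2}$ with a component of $\mathcal Z_H$. By (2.2) and (2.3), $\widetilde T$ is an intermediate covering of a composite
$$\widetilde T_1\times\widetilde T_2\longrightarrow T_1\times T_2\longrightarrow T,$$
where each $\widetilde T_i\to T_i$ is finite. Every irreducible branch divisor of this composite is invariant under translation by the image of $T_1$ or by the image of $T_2$. The same is then true for $\widetilde T\to T$.

Let $\mathcal B$ be an irreducible branch divisor of $\widetilde T\to T$. Let $\mathfrak s$ be the Lie algebra of its stabilizer in $T$; it is a proper subspace of the Lie algebra of $T$. We have shown that
$$\theta^\vee\in\mathfrak s\quad\text{or}\quad\ker\theta=\mathfrak s$$
for *every* long root $\theta$. As the $\theta^\vee$ span the Lie algebra, the second case occurs for some $\theta$. The first case then holds for each long root $\theta'\ne\pm\theta$, so that $\theta'$ is orthogonal to $\theta$. This is false in types $B_n$ $(n\ge3)$, $D$, $E$ and $F$.

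There is thus no branch divisor, and (6.2) follows from the purity of the branch locus. ∎

### 6.3. There are no roots

A connected finite unramified covering of a complex torus is an isogeny. If $\widetilde T\ne T$, there are then a prime $\ell$, a character $\chi$ of $T$ not divisible by $\ell$, and a regular function $\psi$ on $\mathcal Z_G$ such that
$$\chi(t)=\psi(\rho,t)^\ell.\tag{6.3}$$
Since $G$ is simply connected, the coroots of the long roots generate the lattice of cocharacters. Hence there is a long root $\alpha$ such that $\ell$ does not divide $\langle\chi,\alpha^\vee\rangle$.

In each of our types the long roots contain a closed subsystem $A_3$. As they are all conjugate, we can choose it to contain $\alpha$. Number the diagonal entries of the corresponding $\mathrm{SL}_4$ so that $\alpha=t_2/t_3$. The roots orthogonal to this subsystem define a simply connected semisimple group $H$, possibly trivial. The sum of a long root and a root orthogonal to it is never a root, so we get a homomorphism $\mathrm{SL}_4\times H\to G$.

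Fix a complex point $(\rho'',t'')$ of $\mathcal Z_H$. A root of $G$ is either nonconstant on the diagonal torus of $\mathrm{SL}_4$ or is a root of $H$. Hence $t't''$ is regular in $G$ for general $t'$ in that torus. By (1.2) there is a nonzero regular function $\Delta$ on $\mathrm{SL}_4^r$ with the following property: if $\Delta(\rho')\ne0$, then $t't''$ is regular for every ordering $t'$ of the eigenvalues of $\rho'(w)$.

Take for $\rho'$ the homomorphism given by Proposition 4.1. Order the eigenvalues so that the entries of $t'$ have leading terms
$$c_1\tau^L,\qquad c_0\lambda,\qquad c_0\lambda^{-1},\qquad c_{-1}\tau^{-L}.$$
Then $(\rho'\rho'',t't'')$ is a point of $\mathcal Z_G$ over $k'((\tau^{-1}))$. The leading coefficient of $\chi(t't'')$ is a nonzero complex multiple of $\lambda^{\langle\chi,\alpha^\vee\rangle}$. By (6.3) it is an $\ell$-th power in $k'$. The exponent is prime to $\ell$, so $\lambda$ is itself an $\ell$-th power in $k'$. This contradicts (3.5).

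Therefore $\widetilde T=T$, and Theorem 1.1 is proved for $m=1$. ∎

## 7. Powers and finite groups

*Proof of Theorem 1.1.* Let $w=v^m$. The $m$-th roots of a regular semisimple element $g$ lie in its centralizer, which is a torus of dimension $n$. There are thus exactly $m^n$ of them. For general $g$ they all lie in the conjugation-invariant open set over which the fibres of $v$ are nonempty and irreducible. The fibre $w^{-1}(g)$ is the disjoint union of those $m^n$ fibres. ∎

*Proof of Theorem 1.2.* The passage to finite fields is the one used in [11]. Let $\mathcal G$ be the simply connected Chevalley group scheme over $\mathbf Z$ of the given type, of relative dimension $D$. By Theorem 1.1, the geometric generic fibre of $w:\mathcal G^r\to\mathcal G$ is irreducible of dimension $(r-1)D$. This is a constructible property of fibres ([7], §9). It therefore holds over a nonempty open subscheme $U$ of $\mathcal G$, and $U$ meets $\mathcal G_{\mathbf F_p}$ for all large $p$.

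Take such a prime $p>3$, so that the Suzuki and Ree groups do not occur. Then $S$ is the quotient by its centre of $G(\mathbf F_q)$, where $G$ is an $\mathbf F_q$-form of $\mathcal G$ that splits over an extension of degree at most three.

All but $O(q^{D-1})$ elements $g$ of $G(\mathbf F_q)$ lie in $U(\overline{\mathbf F}_p)$. For these, $w^{-1}(g)$ is a geometrically irreducible $\mathbf F_q$-variety, defined by equations whose number and degrees are bounded independently of $q$ and $g$. By the Lang–Weil estimate [9] it has
$$q^{(r-1)D}\bigl(1+O(q^{-1/2})\bigr)$$
rational points. Likewise $|G(\mathbf F_q)|=q^D\bigl(1+O(q^{-1/2})\bigr)$.

These elements $g$ therefore contribute $O(q^{-1/2})$ to the sum (1.1). They carry mass $1-O(q^{-1/2})$ for both distributions, so the other elements also contribute $O(q^{-1/2})$. Finally, $\delta$ does not increase on passing to a quotient group. ∎
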